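\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\def\proof{\par\medskip\noindent{\sc Proof. }}
\def\qed{\hfill$\blacksquare$\par\medskip}
\def\st#1{\par\medskip\noindent\textbf{#1}\ }
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\D{\mathbb D}
\def\V{\mathcal V}\def\cO{\mathcal O}\def\cZ{\mathcal Z}\def\cN{\mathcal N}\def\cY{\mathcal Y}
\def\bH{\mathbf H}\def\Pic{\mathrm{Pic}}\def\Fil{\mathrm{Fil}}
\def\tL{\widetilde\Lambda}

\title{Moduli spaces of polarized varieties of $K3^{[n]}$-type are connected over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the irreducible and the connected components of the moduli space of polarized varieties of $K3^{[n]}$-type in every characteristic. The components found by Apostolov in characteristic zero meet modulo the primes dividing the divisibility of the polarization. As a result, the moduli space of any fixed dimension and degree is connected over $\Z$.
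\end{abstract}

\section{Introduction}

A simply connected compact K\"ahler manifold is \emph{irreducible symplectic} if its holomorphic 2-forms are the multiples of one symplectic form. It is \emph{of $K3^{[n]}$-type} if it deforms to the Hilbert scheme $S^{[n]}$ of a K3 surface $S$. We fix $n\geq2$ and $d\geq1$ and consider primitive polarizations of Beauville degree $2d$ on such manifolds.

Let $\Sigma$ be the set of isometry classes of pairs $(T,h)$, where $T$ is an even positive definite lattice of rank two, $h\in T$ is primitive of square $2d$, and $h^\perp=\Z v$ with $v^2=2n-2$. The group $T/(\Z h+\Z v)$ is cyclic. Its order $t$ divides $2n-2$, and we write $\Sigma=\coprod_t\Sigma_n^{d,t}$. Apostolov [Apo] proved that the complex moduli space has one connected component $\V_T$ for each $T\in\Sigma$, and that $t$ is the divisibility of the polarization on $\V_T$. He deduced that the moduli space can be disconnected even for a fixed polarization type. Onorati [Ono] and Song [Son] extended the count to all known deformation types over $\C$.

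For polarized K3 surfaces the moduli space is irreducible in every characteristic, by a theorem of Madapusi [Mad], which completes [MP1]. In higher dimension, Yang [Yan] constructed moduli spaces of $K3^{[n]}$-type over $\Z_{(p)}$ for $p>n+1$. The aim of this paper is to enumerate the components in all characteristics. The answer changes exactly at the primes dividing some $t$, and these lie outside Yang's range.

We use a variant of Yang's definition. Take the reduced closure of the moduli stack over $\Q$ in the stack of polarized smooth projective varieties over $\Z$. Let $\V$ be the open part of this closure whose geometric points $(X,H)$ have the following properties: $H$ is primitive, $X$ carries a non-degenerate 2-form, and
\begin{equation}
h^{1,0}=h^{0,1}=0,\qquad h^{2,0}=h^{0,2}=1,\qquad h^{1,1}=21.
\end{equation}
This is a Deligne--Mumford stack, locally of finite type. It is separated by the theorem of Matsusaka and Mumford.

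For a prime $p$, let $t_p$ be the $p$-part of $t$. Write $T\leq_pT'$ if $(T,h)$ is isometric to a sublattice of $(T',h)$ of $p$-power index containing $h$ and $v$. Let $T^{(p)}\leq_pT$ be the smallest such sublattice of $T$; its divisibility is $t/t_p$.

\st{Theorem 1.1.}\emph{Let $k$ be an algebraically closed field of any characteristic $p>0$.
\begin{enumerate}
\item[(a)] There is a bijection $T\mapsto Z_T$ from $\Sigma$ to the set of irreducible components of $\V_k$. The component $Z_T$ has dimension $20$ and multiplicity $t_p$.
\item[(b)] $Z_{T'}$ lies in the closure of $\V_T$ if and only if $T\leq_pT'$.
\item[(c)] $Z_T$ and $Z_{T'}$ lie in the same connected component if and only if $T^{(p)}\cong T'^{(p)}$. Thus $\V_k$ has $\sum_{p\nmid t}|\Sigma_n^{d,t}|$ connected components.
\item[(d)] $\V$ is a flat local complete intersection over $\Z$, and every polarized lift of a point of $\V_k$ to characteristic zero is of $K3^{[n]}$-type.
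\end{enumerate}}

\st{Corollary 1.2.}\emph{For all $n$ and $d$, the stack $\V$ is connected.}\medskip

The reason is that a lattice of line bundles can cease to be saturated after reduction modulo $p$. One polarized variety can therefore have lifts with different lattices $T$.

In Ch.~2 we study $\V$ locally, adapting arguments of Deligne [Del1, Del2] and Ogus [Ogu] to a Beauville form which may degenerate modulo $p$. In Ch.~3 we construct points of $\V_k$ whose lifts can be described. In Ch.~4 we show that these points meet every component. There we use the Kuga--Satake method of [MP1] and [Yan], and the essential global input is the irreducibility theorem of [Mad] for special cycles.

\section{Crystalline Invariants}

The second cohomology of a complex manifold of $K3^{[n]}$-type has a distinguished embedding, as $v^\perp$, in the unimodular Mukai lattice $\tL$. Apostolov's lattice $T$ is the saturation of $\Z h+\Z v$, where $h=c_1(H)$. A Hodge isometry which preserves the polarizations and extends to the Mukai lattices is induced by an isomorphism ([Mar, Thm.~1.3, Cor.~9.5, Thm.~9.8]). We write $D(\cdot)$ for discriminant groups.

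We may assume that $k$ has the cardinality of the continuum. Put $W=W(k)$ and $K=W[1/p]$, and identify $\overline K$ with $\C$. A \emph{lift} is a lift over a finite extension of $W$. In this chapter we fix $x=(X,H)\in\V(k)$.

\st{Lemma 2.1.}\emph{The deformation ring of $X$ is $A=W[[t_1,\dots,t_{21}]]$, and that of $(X,H)$ is $A/(g)$ for some $g\in A$. In total degree at most two, the Hodge and de Rham cohomology of the universal deformation is free and commutes with base change. The groups $H^2_{\rm cris}(X)$ and $H^3_{\rm cris}(X)$ are torsion-free, and $\Pic(X)/p$ injects into $H^2_{\rm dR}(X)$.}

\proof Since $T_X\cong\Omega^1_X$, the ring $A$ is a quotient of $W[[t_1,\dots,t_{21}]]$. A lift of $K3^{[n]}$-type gives a point of $\mathrm{Spec}\,A[1/p]$. The family is versal there: an infinitesimal deformation of the generic fibre can be glued to the lift, and the result descends to a finite local $W$-algebra. By Bogomolov's unobstructedness theorem $\dim A[1/p]\geq21$, so $A$ is the full power series ring.

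The Hodge and Betti numbers in question agree at the closed and the generic point of $\mathrm{Spec}\,A$. This gives freeness and base change, and universal coefficients give the absence of torsion. One equation $g$ suffices because $h^{0,2}=1$. Finally, $\Pic(X)/p\to H^1(Z\Omega^1)\to H^2_{\rm dR}(X)$ are injective because $h^{1,0}=h^{0,1}=0$, as in [Del1].\qed

Let $\bH$ be the second de Rham cohomology of the universal deformation, with its connection $\nabla$, Frobenius $F$ and Hodge filtration. Let $\omega$ generate $\Fil^2$, and put $\bH_x=H^2_{\rm cris}(X)$. Let $C_0\subset C_1\subset C_2$ be the conjugate filtration of $\bH/p$; it is horizontal. Since $\omega$ is non-degenerate, the vectors $\nabla_\xi\omega$, for $\xi$ in a basis of the tangent space, form a basis of $\Fil^1/\Fil^2$.

By hard Lefschetz on a lift, the slopes of $F$ are symmetric about $1$. We call $x$ \emph{ordinary} if they are $0,1,\dots,1,2$. Mazur's theorem [BO1, Thm.~8.26] holds for $\bH$, also over formally smooth bases. Up to Frobenius twist, it says that $\{y:Fy\in p^i\bH\}$ reduces to $\Fil^i$ modulo $p$ and is mapped onto $C_i$ by $F/p^i$. Only the degrees at most two are needed for this. Indeed, by Lemma 2.1 the graded pieces of the Nygaard filtration on $\bH$ inject by $F/p^i$ into the $C_i$, which have ranks $1,22,23$. As $\det F$ has valuation $23$, the elementary divisors of $F$ must be $1,p,\dots,p,p^2$, and the assertions follow by comparing ranks.

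We use Kisin's tensor functor $\Lambda\mapsto\mathfrak N(\Lambda)$ from lattices in crystalline representations to free Breuil--Kisin modules over $W[[z]]$. Such a module is determined by its \'etale realization ([BMS, Thm.~4.4]). Let $\D(\Lambda)$ be the crystal obtained at $z=0$. By Lemma 2.1 and [BMS, Thm.~14.6], we have $\D(H^2_{\text{\'et}})=\bH_x$ for every formal lift of $X$. We suppress Tate twists when they play no role.

\st{Lemma 2.2.}\emph{Let the base field have ramification index $e$ over $K$.
\begin{enumerate}
\item[(a)] If the Hodge weights of $\Lambda$ are at least $-w$, a primitive invariant vector of $\Lambda$ vanishes to order at most $ew/(p-1)$ in $\mathfrak N(\Lambda)/p$.
\item[(b)] Suppose that $\Lambda$ has a filtration $\Lambda_{-1}\subset\Lambda_0\subset\Lambda$ with graded pieces $\Z_p(1),\Z_p^r,\Z_p(-1)$. Then $\D(\Lambda)$ is the direct sum of the crystals of these pieces. In particular, its Tate classes are $\Lambda_0/\Lambda_{-1}$.
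\end{enumerate}}

\proof (a) The vector is non-zero modulo $p$ and fixed by Frobenius, whose matrix has poles of order at most $ew$. So its order of vanishing $m$ satisfies $m\geq pm-ew$.

(b) Apply (a) with $w=0$ to $\Lambda(-1)$ and $\Lambda^\vee(-1)$. We obtain a filtration of $\mathfrak N(\Lambda)$ with free graded pieces, which are identified by their \'etale realizations. The induced filtration of $\D(\Lambda)$ splits, because the unit root parts of $\D(\Lambda(-1))$ and $\D(\Lambda^\vee(-1))$ split off over a perfect field.\qed

\st{Proposition 2.3.}\emph{The Beauville form is integral on $\bH_x$, and $(\omega,\cdot)$ is non-zero modulo $p$. The Kodaira--Spencer pairing
\begin{equation}
H^1(T_X)\times H^1(\Omega^1_X)\longrightarrow H^2(\cO_X)
\end{equation}
has rank at least $18$.}

\proof The rigid generic fibre of $\mathrm{Spf}\,A$ is connected, and the $p$-adic cohomology of the universal family forms local systems on it ([SW, Thm.~10.5.1]). Choose a formal lift of $X$ over $W$ and put $\Lambda=H^2_{\text{\'et}}(\Z_p(1))$. Then $\Lambda$, with its top cup product, is isomorphic to the $p$-adic cohomology of a manifold of $K3^{[n]}$-type. By the Fujiki relation, the Galois group preserves the Beauville form up to a character of finite order. This character is crystalline, hence trivial.

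So $\bH_x$ inherits an integral form whose discriminant has the valuation of $2n-2$. The form obtained from any other lift is proportional to it by the Fujiki relation, and the discriminant shows that the factor is a unit.

The form on $\Lambda/p$ has rank at least $22$. Its $22$nd exterior power is therefore a primitive invariant vector of $(\bigwedge^{22}\Lambda^\vee)^{\otimes2}$, whose weights are at least $-2$. By Lemma 2.2(a) it vanishes to order at most $2$. Hence the form on $\bH_x/p$ has rank at least $20$, and its restriction to $\Fil^1$ has rank at least $18$.

Extend the form horizontally over $K[[t_1,\dots,t_{21}]]$. For $y\in\Fil^1$ we have $(y+s\omega)^{2n}=y^{2n}$ for all $s$, so $(\omega,y)=0$ by the Fujiki relation. Differentiating at the chosen lift gives $(\nabla_\xi\omega,y)=-(\omega,\nabla_\xi y)$. Reduction modulo $p$ proves the remaining assertions.\qed

\st{Proposition 2.4.}\emph{The ring $A/(g)$ is flat over $W$, and the ordinary points are dense in $\V_k$.}

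\proof Suppose that $H$ extends over a smooth formal subscheme $N\subset\mathrm{Spf}\,A/p$, and that $N$ is either the whole space or a non-ordinary hypersurface. It suffices to exclude both cases, since for the second assertion we may take $x$ to be a general point of a component.

The map $y\mapsto\int h^{2n-1}y$ is a non-zero horizontal functional on the crystal over $N$. Dividing by a power of $p$ gives a functional $\psi$ which is non-zero modulo $p$ and satisfies $\psi F=pF\psi$. We now work modulo $p$, at the generic point of $N$. By Mazur's theorem, $\psi$ kills $\Fil^2$, and it kills $\Fil^1$ if and only if it kills $C_1$.

Let $G\subset\Fil^1$ be spanned by $\omega$ and its derivatives along $N$. It has codimension at most one in $\Fil^1$, and it lies in every horizontal subspace containing $\omega$. We claim that some horizontal subspace lies between $G$ and $\Fil^1$.

If $\psi$ kills $\Fil^1$, take $\ker\psi$. This covers the case where $N$ is the whole space. Otherwise $N$ is non-ordinary, so slope $2$ does not occur and $\omega\in C_1$. Then $C_1\cap\ker\psi$ has codimension two and contains $G$, so it equals $G$.

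By the claim, (2) vanishes on $T_N\times G$. It then has rank at most two, which contradicts Prop.~2.3.\qed

Polarized deformations are unobstructed in characteristic zero. Hence $A/(g)$ is reduced, with regular generic fibre. We call its irreducible components the \emph{branches} at $x$.

\st{Proposition 2.5.}\emph{Let $x$ be ordinary, and let $\psi$ be a primitive multiple of $(h,\cdot)$ on $\bH_x$.
\begin{enumerate}
\item[(a)] We can write $A=W[[q_1-1,\dots,q_{21}-1]]$ so that a quotient of $\bH$ has a basis $\omega,b_1,\dots,b_{21}$ with $\nabla b_j=0$ and $\nabla\omega=\sum d\log q_j\otimes b_j$.
\item[(b)] Up to a unit, $g=\prod_{\zeta\in\Xi}(q-\zeta)$ for a finite set $\Xi$ of $p$-power roots of unity. Here $q-1$ is a coordinate whose differential at $x$ is proportional to $\xi\mapsto\psi(\nabla_\xi\omega)$. In particular, only one component of $\V_k$ passes through $x$.
\end{enumerate}}

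\proof Divide $\bH$ by its unit root subcrystal. By Mazur's theorem the quotient, with Frobenius $F/p$ and the line $\Fil^2$, is an ordinary Hodge $F$-crystal of level one. By [Del2, Thm.~1.4.2] it has a basis $\omega,b_j$ in which the $b_j$ are horizontal Tate classes and $\omega-\sum\tau_jb_j$ is horizontal of slope two. Here $\tau_j\in K[[t_1,\dots,t_{21}]]$ and $\tau_j(0)\in pW$.

Dwork's lemma gives $\exp(\tau_j-\tau_j(0))\in A$. The map $\log:1+pW\to pW$ is onto, also for $p=2$, as $k$ is algebraically closed. So $\tau_j=\log q_j$ with $q_j\in A$. The $q_j-1$ are coordinates because the $\nabla_\xi\omega$ span $\Fil^1/\Fil^2$.

Scale $\psi$ so that $\psi(b_j)\in\Z_p$, and put $q=\prod q_j^{\psi(b_j)}$. The horizontal extension of $\psi$ takes the value $\log q$ on $\omega$. On a polarized lift we have $(h,\omega)=0$, so $q$ is a root of unity there. Since $A/(g)$ is flat and reduced, (b) follows.\qed

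We now attach a second lattice to a lift of an ordinary point. Suppose that the generic fibre lies in $\V_T$, and let $P=T^\perp\subset\tL$ be its primitive cohomology. By weak admissibility, $H^2_{\text{\'et}}(\Z_p(1))$ has a filtration as in Lemma 2.2(b). Its first step is generated by an isotropic vector $\lambda\in P_p=P\otimes\Z_p$. Put
\[
C=(\Q_p\lambda\cap P_p^\vee)/\Z_p\lambda\ \subset\ D(P)\cong D(T).
\]
This cyclic isotropic $p$-group defines an even overlattice $T^+\supset T$.

If $P$ is primitively embedded in a unimodular lattice with complement $J$, then $C$ corresponds to the saturation of $J_p$ in $\lambda^\perp/\lambda$. Indeed, $y\in J_p^\vee$ lies in this saturation exactly when $y$ is glued to a multiple of $\lambda$.

\st{Proposition 2.6.}\emph{The pair $(T^+,h)$ belongs to $\Sigma$, so that $T\leq_pT^+$.}

\proof We must show that $v$ and $h$ remain primitive in $\lambda^\perp/\lambda$, formed in $\tL_p$. By Prop.~2.3, the parts of $\bH_x$ of slopes $0$ and $2$ pair perfectly. By Lemma 2.2(b), $\lambda$ therefore lies in a unimodular plane of $v^\perp$. The complement of this plane contains $v$ and is isomorphic to $\lambda^\perp/\lambda$, so $v$ remains primitive. By the same lemma, the complement of $v$ in $\lambda^\perp/\lambda$ is the lattice of Tate classes of $\bH_x$. There $h$ is primitive by Lemma 2.1.\qed

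\section{Moduli spaces of sheaves}

We first recall how line bundles deform on a K3 surface $S$ over $k$, with deformation ring $R$. The connecting map
\[
\mathrm{ob}:\Pic(S)\longrightarrow H^2(1+\mathfrak m_R\cO)=\widehat{\mathrm{Br}}(\mathfrak m_R)
\]
is a homomorphism to the formal Brauer group of the universal deformation ([AM]). A line bundle $L$ deforms exactly where $\mathrm{ob}(L)$ vanishes.

Suppose that $S$ has finite height. Then the equations $\mathrm{ob}(L)$, for $L$ in a basis of $\Pic(S)$, have independent differentials on $R/p$. If $S$ is not ordinary, the Hasse invariant can be added to them. Indeed, the differentials are the classes of the $L$ and of $C_0$ in $\Fil^1/\Fil^2$. In the slope decomposition of $H^2_{\rm cris}$ ([Kat]), $\Pic(S)\otimes W$ is a summand of the part of slope one, while $C_0$ and $\Fil^2$ lie in the other two parts.

In particular, $S$ lifts to $W$ with its whole Picard group, and it is a specialization of ordinary surfaces with the same Picard group.

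\st{Lemma 3.1.}\emph{Every even lattice $M$ of signature $(1,2)$ is the Picard lattice of a non-ordinary K3 surface of finite height over $k$.}

\proof The Picard lattice of a supersingular K3 surface of Artin invariant one contains three hyperbolic planes at every prime and is unique in its genus. So it contains $M$ primitively, and we may assume that $M$ contains a nef and big class. The non-ordinary deformations preserving $M$ then form an algebraic family of dimension at least $16$.

Supersingular families have dimension at most $9$ ([Art]), so a very general member has finite height. If its Picard number is $\rho$, the family has dimension at most $19-\rho$ by the above. Hence $\rho=3$, and the Picard lattice is $M$.\qed

\st{Lemma 3.2.}\emph{For every K3 surface $S$ over $k$, the scheme $S^{[n]}$ satisfies (1).}

\proof By semicontinuity, upper bounds suffice. A differential form on $S^{[n]}$ gives an invariant form on $S^n$, since the diagonals have codimension two. This settles $h^{1,0}$ and $h^{2,0}$.

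Let $\rho:S^{[n]}\to S^{(n)}$ be the Hilbert--Chow morphism. We claim that $R^j\rho_*\cO=0$ for $j>0$. This depends only on the completed local rings of $S$, so we may take $S$ ordinary. The Cartier operator is then non-zero on the volume form of $S^{[n]}$, as one checks on $S^n$. Hence $S^{[n]}$ is Frobenius split (cf.~[KT]).

Suppose that $R^j\rho_*\cO\neq0$, and take its stalk over the strict henselization at a generic point of its support. This module has finite length, and Frobenius acts injectively on it. So it is killed by the maximal ideal and contains a non-zero fixed vector. By the Artin--Schreier sequence and proper base change, some fibre of $\rho$ has $H^j_{\text{\'et}}(\mathbb F_p)\neq0$. But the fibres are paved by affine spaces ([ES]), and $H^*_c(\mathbb A^m,\mathbb F_p)=0$ for $m>0$. This proves the claim.

The symmetric K\"unneth formula [SGA4, Exp.~XVII, 5.5] now identifies $R\Gamma(S^{[n]},\cO)$ with the derived divided power $L\Gamma^n(k\oplus k[-2])=\bigoplus_{i=0}^nk[-2i]$. This settles $h^{0,1}$ and $h^{0,2}$.

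For $h^{1,1}=h^1(T_{S^{[n]}})$ we follow the method of [Fan]. First let $n=2$. The universal subscheme is the blow-up of $S\times S$ along the diagonal, with exceptional divisor $E$. The tangent sheaf of $S^{[2]}$ is the direct image of its normal bundle $N$ in $S^{[2]}\times S$, and in every characteristic
\[
0\to \mathrm{pr}_1^*T_S\to N\to\cO_E(2E)\cong\omega_E\to0 .
\]
Here the quotient is the line of smoothings $y^2=a$ of a double point. Thus $\rho_*T_{S^{[2]}}$ is the sheaf of invariant vector fields on $S^2$, and $R^1\rho_*T_{S^{[2]}}$ is the direct image of $\omega_S\cong\cO_S$.

For general $n$, let $U\subset S^{[n]}$ consist of the subschemes with at least $n-1$ points in their support. Its complement has codimension at least two, so restriction to $U$ is injective on $H^1$. \'Etale locally $U$ is $S^{[2]}\times S^{n-2}$. The sections of $R^1\rho_*T_U$ inject into the functions on an open set of $S\times S^{n-2}$ with complement of codimension two, so they contribute at most $1$. The group $H^1(\rho_*T_U)$ injects into the equivariant $H^1$ of the tangent sheaf on an open set of $S^n$ with complement of codimension at least four. As $H^0(T_S)=0$, this is $H^1(T_{S^n})^{\mathfrak S_n}=H^1(T_S)$, of dimension $20$.\qed

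Let $S$ be a K3 surface over $\C$, or of finite height over $k$. Let $v=(r,c,s)$ and $h=(0,B,0)$ lie in its algebraic Mukai lattice $N(S)=\Z\oplus\Pic(S)\oplus\Z$. We say that $S$ is \emph{adapted} to $T\in\Sigma$ if:
\begin{itemize}
\item the saturation of $\Z h+\Z v$ is $(T,h)$, with $h^\perp=\Z v$, and it projects isomorphically onto a primitive sublattice of $\Pic(S)$;
\item $B$ is ample, $r>n$, and $\xi^2<-4r^4$ for every non-zero $\xi\in\Pic(S)$ orthogonal to $B$;
\item some $f\in\Pic(S)$ has $f^2=0$ and $f\cdot c=1$.
\end{itemize}

Such surfaces exist for every $T$. Write $T=\Z v+\Z u$ with $u=(h+\varepsilon v)/t$. Choose multiples $r>n$ and $s\ll0$ of $t$. Define an even lattice $M=\langle c,w,f\rangle$ by
\[
c^2=v^2+2rs,\qquad c\cdot w=(u,v)+\frac{2\varepsilon rs}{t},\qquad w^2=u^2+\frac{2\varepsilon^2rs}{t^2},
\]
together with $f^2=0$, $f\cdot c=1$ and $f\cdot w\gg0$. Then $v\mapsto(r,c,s)$, $u\mapsto(\varepsilon r/t,w,\varepsilon s/t)$ is an isometric embedding, with $B=tw-\varepsilon c$.

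The lattice $M$ has signature $(1,2)$. The definite lattice $B^\perp$ contains $c$ primitively, and its determinant grows with $f\cdot w$, so $c$ is eventually a shortest vector. By Lemma 3.1, after applying the Weyl group, there is a non-ordinary adapted surface with Picard lattice $M$. Deforming and lifting it gives ordinary and complex ones.

\st{Proposition 3.3.}\emph{Let $S$ be adapted to $T$, and let $X=M_S(v)$ be the moduli space of $B$-semistable sheaves with Mukai vector $v$. Let $H$ be the determinant line bundle attached to $h$. Then $x_S=(X,H)$ is a point of $\V$. Over $\C$ it lies in $\V_T$. Over $k$ the Mukai map identifies $\bH_{x_S}$ with $v^\perp$ in the crystalline Mukai lattice of $S$.}

\proof Suppose that a slope-semistable sheaf with vector $v$ has at least two stable factors, with vectors $v_i=(r_i,c_i,s_i)$. The classes $\xi_i=rc_i-r_ic$ are orthogonal to $B$, and they are non-zero because $c$ is primitive. As $v_i^2\geq-2$, we get
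\[
2>\frac{v^2}{r}=\sum\frac{v_i^2}{r_i}-\sum\frac{\xi_i^2}{r^2r_i}>-2r+4r,
\]
which is absurd. So $B$ lies on no wall, and all sheaves in $X$ are slope-stable. They are locally free, since otherwise the double dual would have square at most $2n-2-2r<-2$.

Restriction to a smooth curve in $|mB|$, $m\gg0$, preserves stability by [Lan1, Thm.~5.2], and it is injective on $X$ by Serre vanishing. The resulting finite morphism pulls the ample theta bundle back to $H^m$. So $H$ is ample.

The relative moduli space over a lift of $(S,\Pic(S))$ is projective ([Lan2]), and it is smooth and symplectic by Mukai's argument. Its generic fibre is of $K3^{[n]}$-type, with $H^2=v^\perp$ ([Yos]). This is the distinguished embedding ([Mar, Ch.~9]), so the generic fibre lies in $\V_T$. The class $c$ is primitive in crystalline cohomology, so pairing with $v$ is surjective on the Breuil--Kisin module of the Mukai lattice. Hence $\D(v^\perp)=v^\perp$.

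To check (1), note that reflections and a twist by a line bundle carry $\pm(0,f,0)$ to a vector $(0,f',1)$ with $f'$ nef. For a general polarization, its moduli space is a K3 surface $S^\dagger$ over $W$. Since $f\cdot c=1$, the induced Hodge isometry of Mukai lattices takes $v$, after a twist, to $\pm(1,0,1-n)$. So the generic fibres of $M_S(v)$ and $(S^\dagger)^{[n]}$ are birational ([Mar, Cor.~9.9]).

By [Rie] they are related by mutually inverse integral correspondences. These specialize to $k$ and act on Hodge cohomology ([CR]), so (1) follows from Lemma 3.2. Now $H^2_{\rm cris}(X)=\D(v^\perp)=v^\perp$ as in Ch.~2. Finally, $H$ is primitive because $h$ is primitive in all $\ell$-adic and crystalline realizations.\qed

\st{Proposition 3.4.}\emph{Let $S$ be ordinary and adapted to $T$. Then $|\Xi|=t_p$ at $x_S$, and every branch contains a lift induced by a lift of $(S,c,B)$. The lattices $T_0$ of these lifts are exactly the $T_0\leq_pT$, and each lift has $T_0^+=T$.}

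\proof Let $w$ be the image of $u$ in $\Pic(S)$. Since $\widehat{\mathrm{Br}}\cong\widehat{\mathbb G}_m$, the lifts of $(S,c,B)$ are given by $\mathrm{ob}(c)=1$ and $\mathrm{ob}(w)^t=1$. They form $t_p$ disjoint polydiscs over $\overline K$. If $\mathrm{ob}(w)$ has order $p^j$, then $T_0=\Z v+\Z p^ju$. By Lemma 2.2(b), $T_0^+$ is the saturation of $T_0$ in the crystalline Mukai lattice, which is $T$.

To compare with the branches, tensor all sheaves by $mB$, where $m$ is a large multiple of $p$. Their first Chern class becomes $c'=c+rmB$. This class is ample and defines the same stability as $B$. So $X$ deforms to a projective moduli space over the deformation ring $R'$ of $(S,c')$, which is smooth over $W$.

On $v^\perp$ we have $(h,\cdot)=t(u,\cdot)$, and $(u,\cdot)$ is primitive. The Mukai map is horizontal, so the pullback of $dq$ to $R'/p$ is given by pairing with $w$. It is non-zero, since $w$ and $c'\equiv c$ are independent in $H^1(\Omega^1_S)$. Hence each equation $q=\zeta$, $\zeta\in\Xi$, cuts out one polydisc in the generic fibre of $\mathrm{Spf}\,R'$.

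On this generic fibre the Mukai map is an integral Hodge isometry, so $H$ lifts if and only if $B$ does. The two collections of polydiscs therefore coincide.\qed

\st{Proposition 3.5.}\emph{Let $T_0\leq_pT$ have index $p$. Some point of $\V_k$ is a specialization both of points $x_S$ with $S$ ordinary and adapted to $T$, and of points $x_S$ with $S$ ordinary and adapted to $T_0$.}

\proof Take the non-ordinary adapted surface $S_1$ with Picard lattice $\langle c,w,f\rangle$. It is a specialization of ordinary surfaces adapted to $T$.

Modulo $p$, multiplication by $p$ on $\widehat{\mathrm{Br}}$ is a power series in $y^p$ whose first coefficient is the Hasse invariant $a$. Thus, in additive notation,
\[
\mathrm{ob}(pw)=\mathrm{ob}(w)^p\,b,\qquad b\equiv a\pmod{\mathrm{ob}(w)^p}.
\]
The functions $\mathrm{ob}(c),\mathrm{ob}(f),b,\mathrm{ob}(w)$ vanish at $S_1$ and have independent differentials. So on the smooth locus $\mathrm{ob}(c)=\mathrm{ob}(f)=b=0$, the class $pw$ deforms and $w$ does not. The general surface there has Picard lattice $\langle c,pw,f\rangle$, which contains $B$ because $p\mid t$. It is adapted to $T_0$, and it is in turn a specialization of ordinary such surfaces. Hence $x_{S_1}$ has the required property.\qed

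\section{Enumerating the components}

Fix $T\in\Sigma$ and let $P=T^\perp\subset\tL$. Embed $T$ primitively in $E_8$, with complement $J$ of rank six. Then $P(-1)$ and $J$ glue to an even unimodular lattice $L$ of signature $(26,2)$. We use the following facts about its GSpin Shimura variety ([MP2], [KMP], [HM]).

\begin{itemize}
\item It has a smooth model $\mathcal S$ over $\Z$. The Kuga--Satake abelian scheme defines a finite morphism from $\mathcal S$ to a moduli stack of polarized abelian varieties. At $y\in\mathcal S(k)$ the crystal $L_{{\rm cris},y}$ equals $\D(L_p)$ for any lift. The special endomorphisms of $y$ form a positive definite lattice, saturated in each realization.
\item The stack $\cZ(J)$ of points with an isometric embedding of $J$ into the special endomorphisms is finite and unramified over $\mathcal S$. Let $\cZ^\circ(J)$ be the open part where the embedding is primitive. The coarse space of $\cZ^\circ(J)_\Q$ is the orthogonal Shimura variety of $P$ whose level is the discriminant kernel. It is geometrically connected, as $P$ contains two hyperbolic planes. The same holds for the even overlattices of $J$.
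\item At an ordinary point $y$, the completion of $\mathcal S_W$ is a formal torus. Its characters are the Tate classes of $L_{{\rm cris},y}$, and a special endomorphism deforms exactly on the kernel of its character. This is Serre--Tate theory, cf.~[Noo], [Mad].
\end{itemize}

\st{Theorem 4.1. ([Mad], cf.~[HM])}\emph{Let $L$ be even unimodular of signature $(m,2)$, and let $J'$ be positive definite of rank at most $(m-4)/2$. In every characteristic, $\cZ^\circ(J')_k$ is normal of dimension $m-\mathrm{rk}\,J'$, and its connected components correspond bijectively to those of $\cZ^\circ(J')_{\overline\Q}$.}\medskip

Thus $\cZ^\circ(J')_k$ is irreducible of dimension $20$ for every even overlattice $J'$ of our $J$. Let $\cY$ be the coarse space of the closure of $\cZ^\circ(J)_K$ in $\cZ(J)_W$.

Let $y$ be an ordinary point of this closure, and let $J'$ be the saturation of $J$ among its special endomorphisms. The completion of $\cZ(J)$ at $y$ is the product of a formal torus with $\mathrm{Hom}(J'/J,\widehat{\mathbb G}_m)$. The closure of $\cZ^\circ(J)_K$ corresponds to the faithful characters. So $J'/J$ is cyclic of order $p^j$, and the completed local ring of the closure is a power series ring over $W[\zeta_{p^j}]$. Hence $\cY$ is normal at its ordinary points, and its ordinary locus is a disjoint union of irreducible pieces, distinguished by $J'$.

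Let $\V_T^\sharp$ be the finite cover of $\V_T$ which records an orientation of the primitive cohomology and an identification of its discriminant group with $D(P)$. We require the identification to be induced by an isometry with $(T,h)$. Each component of this cover contains a point $x_S$ with $S$ adapted. There the identification comes from an embedding $T\subset N(S)$, a description which is invariant under $\mathrm{Aut}(\C)$. So $\V_T$ and $\V_T^\sharp$ are defined over $\Q$.

The period map of oriented polarized varieties with level structure is defined over $\Q$ and identifies the \'etale local systems ([Bin], [Yan]). By the Torelli theorem quoted in Ch.~2, it embeds the coarse space of $\V_{T,K}^\sharp$ as an open subset of $\cY_K$.

Remove the non-ordinary points from the special fibre of $\V_W$ and take the coarse space. Let $\cN_T$ be its normalization in the coarse space of $\V^\sharp_{T,K}$. It is normal, separated and birational to $\cY$. Every point of $\cN_T$ over a finite extension of $W$ has an overlattice $T^+\supset T$, as in Prop.~2.6.

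\st{Proposition 4.2.}\emph{The overlattice $T^+$ is constant on the lifts of the points of any one irreducible component of $\cN_{T,k}$. Distinct components give distinct overlattices of $T$.}

\proof We first extend the period map. Let $\Gamma\subset\cN_T\times\cY$ be the closure of its graph. For a smooth proper family over a discrete valuation ring, inertia acts trivially on $P\otimes\Z_\ell$, so the Kuga--Satake variety has potentially good reduction. Hence $\Gamma\to\cN_T$ is proper.

Every point of $\Gamma_k$ lifts to characteristic zero, where $P_p$ is an ordinary representation. So the fibres of $\Gamma_k\to\cN_{T,k}$ lie in the ordinary locus of $\cY_k$, which contains no complete curve. By Zariski's main theorem, $\Gamma$ is the graph of a morphism $\kappa:\cN_T\to\cY$.

Apply Lemma 2.2(b) to $L_p$. It shows that the saturation $J'$ at the reduction of a lift corresponds to the group $C$, and hence to $T^+$. This proves the first assertion.

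Next we show that $\kappa$ contracts no component $D$ of $\cN_{T,k}$. Add level structures and pass to a finite extension $V$ of $W$, with uniformizer $\pi$. By [Epp] we obtain a smooth $V$-scheme $U$ with compatible maps to $\V$ and $\mathcal S$, such that $U_k$ is quasi-finite and dominant over $D$. If $D$ is contracted, some smooth formal curve in $U_k$ has constant image in $\mathcal S$. Lift it to a map $\mathrm{Spf}\,V[[y]]\to U$.

On this disc the Kuga--Satake scheme is constant modulo $\pi$. So its de Rham cohomology has a horizontal basis over $V[[y]][1/p]$ ([BO2]). By the Riemann--Hilbert correspondence on $U_\C$, after enlarging $V$, the primitive part of $\bH[1/p]$ is a flat summand of the endomorphisms of that cohomology. Hence $\bH[1/p]$ has a horizontal basis too, and Prop.~2.5(a) gives
\[
\log q_j(y)\in V[[y]][1/p]\qquad\text{for all }j.
\]
But some $q_j(y)$ is non-constant modulo $\pi$. By Weierstrass preparation it takes every $p$-power root of unity as a value on the open unit disc. Its logarithm then has infinitely many zeros, which is impossible for a non-zero element of $V[[y]][1/p]$.

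So the local ring of $\cN_T$ at $D$ dominates the local ring of $\cY$ at the component labelled $J'$. Both are discrete valuation rings of the same field, so they coincide. As $\cN_T$ is separated, $J'$ determines $D$.\qed

\noindent{\sc Proof of Theorem 1.1.} By Props.~3.4 and 4.2, $\cN_{T,k}$ has exactly one component with $T^+=T$. Let $Z_T$ be the closure of its image in $\V_k$. It contains $x_S$ for every ordinary $S$ adapted to $T$. By Prop.~2.5(b) it is the only component through such a point.

Let $Z$ be any component of $\V_k$. By Prop.~2.4 it is dominated by a component $D$ of some $\cN_{T,k}$. The overlattice $T'$ of $D$ lies in $\Sigma$ by Prop.~2.6. Let $S$ be ordinary and adapted to $T'$. By Prop.~3.4, $x_S$ has a lift with lattices $T\subset T'$. By Prop.~4.2 the corresponding point of $\cN_T$ specializes into $D$. So $x_S\in Z$ and $Z=Z_{T'}$.

Conversely, suppose that a component $D$ of $\cN_{T,k}$ dominates $Z_{T'}$. It contains a point above $x_S$, and the completion of $\cN_T$ there is finite and surjective over the image of a branch in the coarse space. That branch contains one of the lifts of Prop.~3.4. Hence $T\leq_pT'$, and the overlattice of $D$ is isometric to $T'$. Taking $D$ with $T^+=T$ shows that $T\mapsto Z_T$ is injective. Together with Prop.~3.4 this proves the bijection in (a), and (b).

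Now let $x\in\V(k)$ be arbitrary. Two distinct branches at $x$ are divisors in the regular local scheme $\mathrm{Spec}\,A$, so they meet in codimension two. They are disjoint in characteristic zero. Therefore
\begin{equation}
\text{any two branches at $x$ share a component of the special fibre.}
\end{equation}

If some branch did not belong to $\V$, then by (3) the closure of a component of another deformation type would contain some $Z_{T'}$. It would then give a branch at the corresponding point $x_S$, contrary to Prop.~3.4. So the completed local ring of $\V_W$ at $x$ is $A/(g)$, which proves (d). At $x_S$ we have $g\equiv(q-1)^{t_p}$ modulo $p$, up to a unit. This gives the multiplicity in (a).

If $Z_{T_1}$ meets $Z_{T_2}$, then by (3) the closures of $\V_{T_1}$ and $\V_{T_2}$ share some $Z_{T'}$. By (b), $T_1^{(p)}\cong T'^{(p)}\cong T_2^{(p)}$. Conversely, Prop.~3.5 joins $Z_T$ to $Z_{T^{(p)}}$ by a chain of components. This proves (c).\qed

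\noindent{\sc Proof of Corollary 1.2.} By (b), the closures of $\V_T$ and $\V_{T^{(p)}}$ meet. Removing the primes of $t$ one at a time joins every $\V_T$ to the component of $\langle2d\rangle\oplus\langle2n-2\rangle$.\qed

\section{Computations}

The lattice $\Z v+\Z(h+\varepsilon v)/t$ is even exactly when $t\mid 2n-2$ and $t^2\mid d+(n-1)\varepsilon^2$, for $\varepsilon$ prime to $t$. So Theorem 1.1 takes the following form.

\st{Proposition 5.1.}\emph{The irreducible components of $\V_k$ correspond to the pairs $(t,\pm\varepsilon)$ with
\[
t\mid2n-2,\qquad\varepsilon\in(\Z/t\Z)^\times,\qquad d+(n-1)\varepsilon^2\equiv0\pmod{t^2}.
\]
The connected components correspond to the pairs with $p\nmid t$. The two numbers agree if and only if $\V_k$ is reduced.}

\st{Remarks.}

(1) \textbf{Example:} Let $n=16$ and $d=210$. There are five pairs, namely one each for $t=1,3,5$, and $(15,\pm1)$, $(15,\pm4)$. The last two have the same polarization type, as in the examples of [Apo]. The stack $\V_k$ always has five irreducible components. It has two connected components for $p=3$ and $p=5$, and five otherwise. For $p=3$ and $p=5$, the two components with $t=15$ lie in the same connected component.

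(2) Let $n=2$ and $d\equiv3\pmod4$. In characteristic $2$ the moduli space consists of a reduced component and a double component, which meet. Every point of the double component has both a split and a non-split lift.

(3) We make no claim about smooth specializations which violate (1) or whose 2-form degenerates. We also do not prove that $\V$ is of finite type at the primes $p\leq n+1$.

\section*{References}
{\small\parindent0pt\parskip2pt
[Apo] A. Apostolov, \emph{Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected}, arXiv:1109.0175.

[Art] M. Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. ENS 7 (1974).

[AM] M. Artin, B. Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. ENS 10 (1977).

[Bin] W. Bindt, \emph{Hyperk\"ahler varieties and their relation to Shimura stacks}, thesis, Amsterdam, 2021.

[BMS] B. Bhatt, M. Morrow, P. Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

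[BO1] P. Berthelot, A. Ogus, \emph{Notes on crystalline cohomology}, Princeton, 1978.

[BO2] P. Berthelot, A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).

[CR] A. Chatzistamatiou, K. R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011).

[Del1] P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868.

[Del2] P. Deligne, \emph{Cristaux ordinaires et coordonn\'ees canoniques}, ibid.

[Epp] H. Epp, \emph{Eliminating wild ramification}, Invent. Math. 19 (1973).

[ES] G. Ellingsrud, S. A. Str\o mme, \emph{On the homology of the Hilbert scheme of points in the plane}, Invent. Math. 87 (1987).

[Fan] B. Fantechi, \emph{Deformation of Hilbert schemes of points on a surface}, Compositio Math. 98 (1995).

[HM] B. Howard, K. Madapusi, \emph{Kudla's modularity conjecture on integral models of orthogonal Shimura varieties}, preprint, 2022.

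[Kat] N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

[KMP] W. Kim, K. Madapusi Pera, \emph{2-adic integral canonical models}, Forum Math. Sigma 4 (2016).

[KT] S. Kumar, J. F. Thomsen, \emph{Frobenius splitting of Hilbert schemes of points on surfaces}, Math. Ann. 319 (2001).

[Lan1] A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

[Lan2] A. Langer, \emph{Moduli spaces of sheaves in mixed characteristic}, Duke Math. J. 124 (2004).

[Mad] K. Madapusi, \emph{Connected components of special cycles on Shimura varieties}, arXiv:2505.02084.

[Mar] E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Springer Proc. Math. 8 (2011).

[MP1] K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).

[MP2] K. Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compositio Math. 152 (2016).

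[Noo] R. Noot, \emph{Models of Shimura varieties in mixed characteristic}, J. Algebraic Geom. 5 (1996).

[Ogu] A. Ogus, \emph{Supersingular K3 crystals}, Ast\'erisque 64 (1979).

[Ono] C. Onorati, \emph{Connected components of moduli spaces of irreducible holomorphic symplectic manifolds of Kummer type}, arXiv:1608.06465.

[Rie] U. Rie\ss, \emph{On the Chow ring of birational irreducible symplectic varieties}, Manuscripta Math. 145 (2014).

[SGA4] \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, vol.~3, Lecture Notes in Math. 305.

[Son] J. Song, \emph{On the image of the period map for polarized hyperk\"ahler manifolds}, arXiv:2101.04791.

[SW] P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Princeton, 2020.

[Yan] Z. Yang, \emph{On irreducible symplectic varieties of $K3^{[n]}$-type in positive characteristic}, arXiv:1911.05653.

[Yos] K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
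\par}
\end{document}
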